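# Lusztig's classification at roots of unity and in banal characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig classified the simple modules of his geometric affine Hecke algebras when the parameter is 1 or is not a root of unity, and deduced the classification of complex unipotent representations of simple $p$-adic groups. We remove the hypothesis on the parameter. The simple modules always inject canonically into Lusztig's parameter set, and the injection is bijective exactly when the parahoric subalgebras are semisimple. The method applies to arbitrary unequal parameters and to positive characteristic. As an application we classify the unipotent representations modulo banal primes that do not divide the order of the Weyl group.

## 1. Introduction

### Known results

Let $H=H(G\vartheta,G_J,\mathcal C,\mathcal F)$ be a geometric affine Hecke algebra, and let $\mathfrak R=\mathfrak R(G\vartheta,G_J,\mathcal C,\mathcal F)$ be its set of Langlands parameters $(f,\rho)$ [L, §§7–8]. Extending [KL] and [L2], Lusztig constructs a bijection $\operatorname{Irr}H_{v_0}\leftrightarrow\mathfrak R$ when $v_0\in\mathbb C^*$ is 1 or is not a root of unity [L, 10.4]. It uses a choice of $\log v_0$, and he expects it to be independent of that choice. The case $v_0=\sqrt q$ classifies the complex unipotent representations [L, 10.11].

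The best later results known to me are these.

* For **equal parameters**, Xi [X] proved that the classification holds whenever $v_0^2$ is not a root of the Poincaré polynomial. See also the announcement [Gr]. Xi uses the asymptotic ring. For unequal parameters that ring rests on Lusztig's conjectures P1–P15, which are known only in special cases (see [DP]).
* Classical types at roots of unity have been treated by canonical bases [AM, VV]. Over $\mathbb C$, Liu classified the simple modules of the degenerate double affine Hecke algebras of Lusztig and Yun [Li1]. He also constructed an algebraic quotient functor from such module categories to those of affine Hecke algebras [Li2].
* For general unequal parameters, Solleveld classified the simple modules when the parameters are **positive** [S1, S2]. He notes that it is difficult to predict which roots of unity cause problems [S1, §5.4]. Computations of Ciubotaru and He [CH, §7] point to semisimplicity of the parahoric subalgebras.
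* The **complex** unipotent correspondence is known for all reductive groups [S3]. Modulo $\ell$, there are Vignéras's correspondence for $GL_n$ [V] and Zhu's correspondence of derived categories [Z].

### New results

Let $H$ now be any affine Hecke algebra as in [L, 1.2]. It has a root datum $(X,R,Y,\check R)$, a Weyl group $W$ and an arbitrary parameter set $(\lambda,\lambda^*)$. We regard it as a $\mathbb Z[v^{\pm1}]$-algebra.

Let $k$ be an algebraically closed field. For $v_0\in k^*$, write $H_{v_0}$ for the specialization at $v=v_0$. Its *parahoric subalgebras* are the finite standard parabolic subalgebras in the Iwahori–Matsumoto presentation.

After adjoining a root of $v$, we construct in §3:

* a set $\mathcal P(k)$;
* a function $p\mapsto|p|\ge0$ on it, taking finitely many values;
* $H\otimes k$-modules $E_p$, free of finite rank over $k[v^{\pm1}]$.

None of these depends on $v_0$.

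**Theorem A.** *Let $v_0\in k^*$ be arbitrary.*

*(a) Each $E_p(v_0)$ has a quotient $D_p$, simple or zero, such that the nonzero $D_p$ list the simple $H_{v_0}$-modules without repetition, and*
$$[E_p(v_0)]=[D_p]+\sum_{|p'|>|p|}n_{pp'}[D_{p'}],\qquad n_{pp'}\in\mathbb N.\tag{1}$$

*(b) If $\operatorname{char}k\nmid|W|$, the following are equivalent:*

1. *$D_p\ne0$ for every $p$;*
2. *$H_{v_0}$ has finite global dimension;*
3. *all parahoric subalgebras of $H_{v_0}$ are semisimple.*

By (1), the label of a simple module $D$ is the unique $p$ of largest norm such that $D$ occurs in $E_p(v_0)$. When (b) applies and condition 3 holds, comparison with $v_0=1$ gives a bijection $\operatorname{Irr}H_{v_0}\leftrightarrow\operatorname{Irr}k[X\rtimes W]$.

For $f\in G\vartheta$, write $f=f_sf_u$ for the Jordan decomposition. Let $h_f$ be the neutral element of an $\mathfrak{sl}_2$-triple containing $\log f_u$, and let $|h_f|$ be its Killing norm.

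**Theorem B.** *Let $H$ be geometric. Then no root of $v$ is needed, and $\mathcal P(\mathbb C)$ is canonically identified with $\mathfrak R$, with $|p|^2-|h_f|^2$ constant. Moreover:*

*(a) For every $v_0\in\mathbb C^*$, (1) defines an injection $\operatorname{Irr}H_{v_0}\hookrightarrow\mathfrak R$.*

*(b) It is bijective if and only if the parahoric subalgebras of $H_{v_0}$ are semisimple.*

*(c) If $v_0$ is not a root of unity, it is Lusztig's bijection. That bijection is therefore independent of $\log v_0$.*

Now let $\mathcal G=\mathbf G(K)$, where $\mathbf G$ is adjoint simple and splits over an unramified extension of the nonarchimedean local field $K$. Lusztig labels the complex unipotent representations $\pi(f,\rho)$ of $\mathcal G$ by a subset $\mathfrak R_{\mathcal G}\subset\mathfrak R(G\vartheta)$ [L, 10.11–10.12].

A prime $\ell$ is *banal* if it divides the pro-order of no compact open subgroup of $\mathcal G$. An irreducible smooth $\overline{\mathbb F}_\ell$-representation is *unipotent* if its restriction to some parahoric subgroup contains the reduction of a cuspidal unipotent representation. Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$.

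**Theorem C.** *Suppose that $\ell$ is banal and does not divide the order of the Weyl group of $G$. Then there is a bijection $(f,\rho)\mapsto\bar\pi(f,\rho)$ from*
$$\{(f,\rho)\in\mathfrak R_{\mathcal G}: f_s\text{ has finite order prime to }\ell\}$$
*onto the isomorphism classes of unipotent $\overline{\mathbb F}_\ell$-representations of $\mathcal G$.*

*The reduction modulo $\ell$ of the Hecke module of $\pi(f,\rho)$ contains that of $\bar\pi(f,\rho)$ once. All its other constituents have parameters $(f',\rho')$ with $|h_{f'}|>|h_f|$.*

When condition 3 fails, we do not give a closed combinatorial description of $\{p:D_p\neq0\}$.

### Sources of the method

We realize $H$ as a corner $eAe$ of an algebra attached to a finite hyperplane arrangement. The construction draws on the residue description of Hecke algebras [GKV], on Liu's quiver double Hecke algebras [Li2], and on Webster's weighted KLR algebras. The nearest-point argument in §3 is modelled on the Langlands classification. Obtaining triangularity from a cover follows [CGG]. The depth argument in §4 is familiar from the theory of noncommutative crepant resolutions.

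## 2. An enlargement of $H$

Extend $\lambda,\lambda^*$ by $W$-invariance. For $\alpha\in R$ put
$$\big(m_{(\alpha,1)},m_{(\alpha,-1)}\big)=\begin{cases}(2\lambda(\alpha),\,0)&\check\alpha\notin2Y,\\ (\lambda(\alpha)+\lambda^*(\alpha),\ \lambda(\alpha)-\lambda^*(\alpha))&\check\alpha\in2Y.\end{cases}$$
Let $\Sigma$ be the set of $\sigma=(\alpha,\epsilon)$ with $m_\sigma\ne0$. Let $S=\mathbb Z[v^{\pm1}][\theta_x:x\in X]$, with fraction field $F$. Put
$$z_\sigma=v^{m_\sigma}\theta_\alpha-\epsilon,\qquad z_\alpha=\prod_{(\alpha,\epsilon)\in\Sigma}z_{(\alpha,\epsilon)},\qquad\delta_\alpha=\prod_{(\alpha,\epsilon)\in\Sigma}(\theta_\alpha-\epsilon).$$
By [L1, §§3, 5], $H$ is the subring of $F\rtimes W$ generated by $S$ and the elements
$$T_{s_\alpha}=(1+s_\alpha)z_\alpha\delta_\alpha^{-1}-1\qquad(\alpha\text{ simple}).$$

The $z_\sigma$ are **pairwise coprime**, both in $S$ and over any field of characteristic $\ne2$. Indeed, a common factor of $z_\sigma$ and $z_{\sigma'}$ forces $(\alpha',m_{\sigma'})=\pm(\alpha,m_\sigma)$ and $\epsilon'=\epsilon$. The minus sign is impossible, because $m_{(-\alpha,\epsilon)}=m_{(\alpha,\epsilon)}\neq0$.

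### The arrangement

Give $V=Y\otimes\mathbb R$ a rational $W$-invariant inner product. The hyperplanes $\alpha=0$ are the *mirrors*. The hyperplanes $a_\sigma=0$, where $a_\sigma=\alpha+m_\sigma$, are the *walls*. No wall is a mirror. Together they cut $V$ into finitely many *regions*, which are permuted by $W$. Let $C_\infty$ be the region containing all sufficiently dominant points.

For regions $C,C'$, let $d(C',C)$ be the number of mirrors separating them. Put
$$\phi_C=\prod_{a_\sigma(C)<0}z_\sigma,\qquad z(C',C)=\prod_{a_\sigma(C)>0>a_\sigma(C')}z_\sigma,\qquad\delta(C',C)=\prod_{\alpha(C)>0>\alpha(C')}\delta_\alpha.$$
Then $w(\phi_C)=\phi_{wC}$ and $\phi_C/\phi_{C'}=z(C,C')/z(C',C)$.

Let $\mathcal N$ be the ring of operators $\sum f_ww$ that preserve $S$ and have all $f_w\in S[\delta_\alpha^{-1}:\alpha\in R]$. It contains $S$, $W$ and $\partial_\alpha=\delta_\alpha^{-1}(1-s_\alpha)$. Define
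$$A(C',C)=\mathcal N\cap\phi_{C'}\mathcal N\phi_C^{-1},\qquad A=\bigoplus_{C',C}A(C',C).$$
This is a ring under matrix multiplication, with diagonal idempotents $e_C$. The ring $S$ embeds diagonally, and $S^W$ is central. Note that
$$z(C',C)\in A(C',C),\qquad w\in A(wC,C).$$
In particular $w$ identifies $e_CM$ with $e_{wC}M$ for every $A$-module $M$.

**Lemma 1.** *Let $D=\sum f_uu\in A(C',C)$. Suppose that $w$ maximizes $d(C',uC)$ among the $u$ with $f_u\ne0$. Then*
$$f_w\in\frac{z(C',wC)}{\delta(C',wC)}\,S.$$

*Proof.* For $g\in S$, replacing $D$ by $Dg-u(g)D\in\mathcal N$ multiplies each coefficient $f_{u'}$ by $u'(g)-u(g)$. Do this successively for all $u\ne w$ in the support of $D$. We obtain
$$f_w\prod_u\big(w(g_u)-u(g_u)\big)\in S\qquad\text{for all choices of }g_u\in S.$$

Let $\varpi$ be a prime factor of some $\delta_\alpha$. If $u\ne s_\alpha w$, choose $g_u=\theta_x$ with $wx-ux\notin\mathbb Q\alpha$. The corresponding factor is prime to $\varpi$. If $u=s_\alpha w$, we can make the factor a unit times $\theta_{j\alpha}-1$ with $j\ne0$, and this is squarefree.

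So $f_w$ has at most a simple pole at $\varpi$, and has none unless $f_{s_\alpha w}\ne0$. In that case $d(C',s_\alpha wC)\le d(C',wC)$, so the mirror of $\alpha$ separates $C'$ from $wC$. Hence $f_w\,\delta(C',wC)\in S$.

The same argument applies to $\phi_{C'}^{-1}D\phi_C\in\mathcal N$. It gives
$$f_w\,\delta(C',wC)\,z(wC,C')/z(C',wC)\in S.$$
Coprimality of the $z_\sigma$ finishes the proof. ∎

A *minimal gallery* $\gamma$ from $C$ to $C'$ is a sequence $C=C_0,\dots,C_r=C'$ of successively adjacent regions that crosses no hyperplane twice. To a step across a wall we attach $z(C_{i+1},C_i)$. To a step across a mirror we attach $\partial_\alpha$, where $\alpha(C_i)>0$. The latter lies in $A(C_{i+1},C_i)$, because $\phi_{C_i}=\phi_{C_{i+1}}$ is $s_\alpha$-invariant.

Let $\psi_\gamma\in A(C',C)$ be the composite. Then
$$\psi_\gamma=\frac{z(C',C)}{\delta(C',C)}+\sum_{d(C',uC)<d(C',C)}f_uu.\tag{2}$$
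To see this, expand the product. Choosing the reflection term at $j\ge1$ of the mirrors produces an element $u\in W$. Folding $\gamma$ at those mirrors gives a gallery from $uC$ to $C'$ with $j$ fewer mirror crossings.

**Proposition 2.** *(a) For each $w\in W$ choose a minimal gallery $\gamma_w$ from $wC$ to $C'$. The elements $\psi_{\gamma_w}w$ form a basis of $A(C',C)$, both as a left and as a right $S$-module.*

*(b) With $e=e_{C_\infty}$, we have $eAe=H$.*

*Proof.* (a) Independence follows from (2). By Lemma 1, a maximal term of any element can be removed by subtracting a left or right multiple of some $\psi_{\gamma_w}w$. Otherwise this changes only terms with smaller $d$. Spanning follows by induction.

(b) Let $\alpha$ be simple. Since $\delta_\alpha^{-1}+\delta_{-\alpha}^{-1}$ is an integer,
$$\partial'_\alpha:=(1+s_\alpha)\delta_\alpha^{-1}=\partial_\alpha+(\delta_\alpha^{-1}+\delta_{-\alpha}^{-1})s_\alpha\in\mathcal N.$$
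The element $\phi=\phi_{C_\infty}=\prod_{\beta<0}z_\beta$ is $z_{-\alpha}$ times an $s_\alpha$-invariant. Therefore $T_{s_\alpha}+1=\partial'_\alpha z_\alpha$ and $\phi^{-1}(T_{s_\alpha}+1)\phi=z_\alpha\partial'_\alpha$ both lie in $\mathcal N$. So $H\subset eAe$. Finally,
$$T_w=\frac{z(C_\infty,wC_\infty)}{\delta(C_\infty,wC_\infty)}\,w+\text{shorter terms},$$
so the $T_w$ span $eAe$ over $S$ as in (a). ∎

A subscript $k$ denotes extension of scalars from $\mathbb Z$, and $A_{v_0}=A_k/(v-v_0)$. This algebra is finite over its central subalgebra $k[X]^W$, so its simple modules are finite dimensional.

## 3. Standard modules and proof of Theorem A(a)

For $y\in V$, let $W_y$ be its stabilizer and let $\mathfrak C_y$ be the set of regions whose closure contains $y$. Put
$$e_y=\sum_{C\in\mathfrak C_y}e_C,\qquad A^y=\bigoplus_{C,C'\in\mathfrak C_y}A(C',C)\cap(F\rtimes W_y).$$
A minimal gallery between members of $\mathfrak C_y$ crosses only hyperplanes through $y$. The proof of Proposition 2 therefore shows that the $\psi_{\gamma_w}w$ with $w\in W_y$ form a left and right basis of each block of $A^y$.

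For any region $C$, let $C_y$ be the unique member of $\mathfrak C_y$ lying on the same side as $C$ of every hyperplane through $y$.

**Lemma 3.** *For every region $C'$ there is an isomorphism of right $A^y$-modules*
$$e_{C'}Ae_y\cong\bigoplus_{g\in W/W_y}e_{(g^{-1}C')_y}A^y.$$
*Likewise, $e_yA$ is a projective left $A^y$-module.*

*Proof.* For each coset representative $g$ put $C_g=(g^{-1}C')_y$. Let $\gamma$ be a minimal gallery from $gC_g$ to $C'$. It crosses no hyperplane through $gy$. Put $b_g=\psi_\gamma g\in A(C',C_g)$.

Let $C\in\mathfrak C_y$ and $w\in W_y$, and let $\gamma'$ be a minimal gallery from $wC$ to $C_g$. The gallery $g\gamma'$ crosses only hyperplanes through $gy$. So $g\gamma'$ followed by $\gamma$ is a minimal gallery $\gamma''$, and
$$b_g\,\psi_{\gamma'}w=\psi_{\gamma''}\,gw.$$
By Proposition 2 these elements form a right $S$-basis of $A(C',C)$. Thus left multiplication by the $b_g$ gives the isomorphism.

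The left-hand statement is proved in the same way, using galleries from $gC$ to $(gC)_y$ for $g\in W_y\backslash W$. ∎

Let $y(C)$ be the point of $\overline C$ nearest to $0$. These points form a finite $W$-stable set $\Lambda\subset Y\otimes\mathbb Q$. Replacing $v$ by an $N$-th root multiplies $\lambda$, $\lambda^*$ and $\Lambda$ by $N$. **Until §6 we may and do assume $\Lambda\subset Y$.**

The key observation is that **$A^y$ is a constant family in $v$**. For $y\in Y$, put $\theta'_x=v^{-\langle x,y\rangle}\theta_x$ and $S'=\mathbb Z[\theta'_x:x\in X]$. This ring is $W_y$-stable. For a wall through $y$ we have $z_\sigma=\theta'_\alpha-\epsilon$, and for a mirror through $y$ we have $\theta_\alpha=\theta'_\alpha$.

So the basis elements of $A^y$ have coefficients in $\operatorname{Frac}S'$. By (2), their $S'$-span $B^y$ consists of all elements of $A^y$ with such coefficients. It is therefore a ring, and
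$$A^y=B^y\otimes\mathbb Z[v^{\pm1}].$$

**Definition.** $\mathcal P(k)$ is the set of pairs $p=(y,\tau)$, where $y\in\Lambda$ is dominant and $\tau$ is a simple $B^y_k$-module, up to isomorphism, such that
$$e_C\tau=0\quad\text{for all }C\in\mathfrak C_y\text{ with }y(C)\ne y.\tag{3}$$
Put
$$|p|=|y|,\qquad\Delta_p=A_ke_y\otimes_{A_k^y}\tau[v^{\pm1}],\qquad E_p=e\Delta_p.$$

By Lemma 3 these modules are free of finite rank over $k[v^{\pm1}]$. Let $T=\operatorname{Hom}(X,k^*)$, and let $s_p\in T$ be a weight of $S'$ on $\tau$. Then $\Delta_p(v_0)$ has central character $W(s_pv_0^y)$.

For a nonzero $A_{v_0}$-module $M$, put $\|M\|=\min\{|y(C)|:e_CM\ne0\}$.

**Proposition 4.** *We have $e_y\Delta_p(v_0)=\tau$. The module $\Delta_p(v_0)$ has a unique simple quotient $L_p$, and $\|L_p\|=|p|$. Every composition factor $L$ of the kernel of $\Delta_p(v_0)\to L_p$ has $\|L\|>|p|$. The map $p\mapsto L_p$ is a bijection $\mathcal P(k)\to\operatorname{Irr}A_{v_0}$.*

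*Proof.* By Lemma 3,
$$e_C\Delta_p(v_0)=\bigoplus_{g\in W/W_y}e_{(g^{-1}C)_y}\tau.$$
Suppose the summand for $g$ is nonzero. By (3), $y$ is the point nearest to $0$ in the closure of $(g^{-1}C)_y$. So that region lies in the half-space
$$\{x:(x-y,y)\ge0\}.$$
Its tangent cone at $y$ lies there too, and this cone contains $g^{-1}\overline C$. The unique point of minimal norm in the half-space is $y$.

This has two consequences. First, $|y(C)|\ge|y|$, with equality only if $y(C)=gy$. Second, if $y\in\overline C$ then $g^{-1}y=y$, which proves $e_y\Delta_p(v_0)=\tau$.

Since $\tau$ is simple and generates $\Delta_p(v_0)$, a submodule $M$ is proper exactly when $e_yM=0$. So there is a unique maximal submodule. It is killed by all $e_{gy}$, and hence its composition factors have norm greater than $|y|$. The quotient $L_p$ determines $Wy$, as the set of points of minimal norm among the $y(C)$ with $e_CL_p\ne0$. It then determines $\tau=e_yL_p$.

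Conversely, let $L$ be simple. Choose $C$ with $e_CL\ne0$ and $|y(C)|=\|L\|$, such that $y=y(C)$ is dominant. If $C'\in\mathfrak C_y$ and $y(C')\ne y$, then $|y(C')|<|y|$, so $e_{C'}L=0$. Any simple $B^y_k$-submodule $\tau\subset e_yL$ therefore satisfies (3). Adjunction gives a surjection $\Delta_{(y,\tau)}(v_0)\to L$. ∎

The functor $M\mapsto eM$ is exact. It gives a bijection from the simple $A_{v_0}$-modules with $eL\ne0$ onto the simple $H_{v_0}$-modules. Setting $D_p=eL_p$ proves Theorem A(a). ∎

## 4. Proof of Theorem A(b)

Assume $\operatorname{char}k\nmid|W|$ and put $n=\operatorname{rank}X$. Condition 1 is equivalent to $A_{v_0}eA_{v_0}=A_{v_0}$. When it holds, $A_{v_0}$ and $H_{v_0}$ are Morita equivalent.

**Condition 3 implies $\operatorname{gl.dim}H_{v_0}\le n$.** We use the standard resolution, as in [OS]. Write $H_{v_0}=H_a\rtimes\Omega$, where $H_a$ is the Hecke algebra of $W_a=\mathbb ZR\rtimes W$ and $\Omega\cong X/\mathbb ZR$.

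Let $M$ be an $H_a$-module and let $I$ be a face of the fundamental alcove. The map
$$k[W_a/W_I]\otimes M\to H_a\otimes_{H_I}M,\qquad w\otimes m\mapsto T_w\otimes T_w^{-1}m,$$
is a well-defined linear isomorphism, compatible with the face maps. The cellular chain complex of the apartment thus gives a resolution of $M$, of length $\operatorname{rank}R$, by sums of modules $H_a\otimes_{H_I}M$. These are projective by condition 3.

The torsion subgroup of $\Omega$ has order dividing $|W|$. So the crossed product raises the global dimension by at most $\operatorname{rank}\Omega$ [MR, §7.5]. This gives the bound.

**3 ⇒ 1.** Localize $A_k$, $H_k$ and $S_k$ at a maximal ideal of $S_k^W$ containing $v-v_0$. In this step we write $A,H,S$ for the localizations. The ring $S$ is a regular semilocal domain of dimension $n+1$.

Choose a system of parameters $v-v_0,f_1,\dots,f_n$ of the local ring $S^W$. It is a regular sequence on $P=eA$, because $P$ is free over $S$. Put $\overline P=P/(v-v_0)P$.

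Dividing a finitely generated module by a central element of the radical that is regular on it raises its projective dimension by one. Over $H/(v-v_0)$ we therefore have
$$\operatorname{pd}\overline P+n=\operatorname{pd}\big(\overline P/(f_1,\dots,f_n)\overline P\big)\le n.$$
So $\overline P$ is projective. The element $v-v_0$ lies in the radical and is regular on $H$ and on $P$. Hence $P$ is projective over $H$.

Consequently multiplication
$$Ae\otimes_HeA\longrightarrow A\tag{4}$$
is a map between finitely generated projective left $S$-modules.

For each region $C$ and each $w\in W$, the element $z(C,wC_\infty)z(wC_\infty,C)\,e_C$ lies in $AeA$. In particular (4) becomes an isomorphism after inverting $\prod_\sigma z_\sigma$.

Fix $C$. The element $z(C,wC_\infty)z(wC_\infty,C)$ is the product of the $z_\sigma$ whose walls separate $C$ from $wC_\infty$. No wall separates $C$ from every $wC_\infty$, and the $z_\sigma$ are pairwise coprime. So, as $w$ varies, these products have no common factor.

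The cokernel of (4) is thus supported in codimension at least two on $\operatorname{Spec}S$. The determinant of (4) is then a unit, and $AeA=A$. This holds at every maximal ideal containing $v-v_0$, which proves condition 1.

**1 ⇒ 2.** Condition 3 holds at $v=1$ by Maschke's theorem. By the previous steps, $A_1$ has global dimension at most $n$.

Take a projective resolution of $\Delta_p(1)$ of length at most $n$, and multiply it by $e_y$. By Lemma 3 and Proposition 4, the result is a projective resolution of $\tau$ over $B^y_k$. Inducing this resolution at $v=v_0$ gives $\operatorname{pd}\Delta_p(v_0)\le n$.

By descending induction on $|p|$, all $L_p$ have projective dimension at most $n+|\Lambda|$. Since $A_{v_0}$ is finite over a central Noetherian ring, its global dimension is finite. Morita equivalence gives condition 2.

**2 ⇒ 3.** The algebra $H_{v_0}$ is free on both sides over a parahoric subalgebra $H_I$, and contains it as a bimodule summand. Hence $\operatorname{gl.dim}H_I\le\operatorname{gl.dim}H_{v_0}$. A finite-dimensional symmetric algebra of finite global dimension is semisimple. ∎

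By Proposition 4, only finitely many $p$ have a given central character at $v_0$. So when condition 3 fails, *no* bijection $\mathcal P(k)\leftrightarrow\operatorname{Irr}H_{v_0}$ preserves central characters.

## 5. Tempered modules and reduction modulo $\ell$

Let $\zeta:k^*\to\mathbb R$ be a homomorphism with $\zeta(v_0)=1$. It induces a map $\zeta:T\to V$. Let $V^+$ be the closed dominant cone. As in [L, 1.3], a module is *$\zeta$-tempered* if $(\zeta(t),V^+)\ge0$ for all its weights $t$.

**Proposition 5.** *The simple $\zeta$-tempered $H_{v_0}$-modules are exactly the $E_p(v_0)$ with $\zeta(s_p)=0$, without repetition.*

*Proof.* Let $M\ne0$ be a finite-dimensional $A_{v_0}$-module with central character $Wt_0$. For $t\in Wt_0$, let $U_t$ be the union of the closures $\overline C$ such that the generalized weight space $(e_CM)_t$ is nonzero.

The elements $z(C',C)$ and $z(C,C')$ commute with $S$. They show that $(e_CM)_t\cong(e_{C'}M)_t$ unless a wall with $z_\sigma(t,v_0)=0$ separates $C$ from $C'$. All such walls pass through $\zeta(t)$ and are parallel to mirrors. Moreover $(e_{wC_\infty}M)_t\cong(eM)_{w^{-1}t}$. Hence
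$$U_t=\bigcup_{w:\ (eM)_{w^{-1}t}\ne0}\big(\zeta(t)+wV^+\big).$$

It follows that $eM\ne0$ and $\|M\|\le|\zeta(t_0)|$. Equality holds exactly when $eM$ is tempered. In that case $\zeta(t)$ is the unique point of minimal norm in each nonempty $U_t$.

Now take $t=s_pv_0^y$, so that $\zeta(t)=\zeta(s_p)+y$. If $\zeta(s_p)=0$, every composition factor of $\Delta_p(v_0)$ has norm at most $|y|$. By Proposition 4, $\Delta_p(v_0)=L_p$. So $E_p(v_0)=D_p$ is simple and tempered.

Conversely, suppose $D_p$ is tempered. For $M=L_p$ we have $y\in U_t$ and $|y|=\|M\|$. Hence $y=\zeta(t)$, that is, $\zeta(s_p)=0$. ∎

Put $\mathfrak o=\overline{\mathbb Z}_\ell\subset\mathbb C$. If $p=(y,\tau)\in\mathcal P(\mathbb C)$ and $s_p$ has finite order, then $\tau$ has an $\mathfrak o$-valued central character. Since $B^y$ is finite over $(S')^{W_y}$, the module $\tau$ contains a $B^y$-stable $\mathfrak o$-lattice. Let $\bar\tau$ be its reduction.

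**Proposition 6.** *Let $k=\overline{\mathbb F}_\ell$ with $\ell\nmid|W|$. If $s_p$ has finite order prime to $\ell$, then $\bar\tau$ is simple. The map $p\mapsto\bar p=(y,\bar\tau)$ is a bijection from the set of such $p$ onto $\mathcal P(k)$. The module $E_{\bar p}$ is the reduction of a lattice in $E_p$.*

*Proof.* Reduction identifies $T(k)$, equivariantly, with the elements $s\in T(\mathbb C)$ of finite order prime to $\ell$. Fix such an $s$. Over either field, let $\mathcal P_s$ be the set of $p$ with $s_p\in Ws$. Taking composition factors of $\bar\tau$ defines a map
$$\operatorname{red}:\mathbb Z\mathcal P_s(\mathbb C)\to\mathbb Z\mathcal P_s(k),$$
which preserves the grading by $|p|$.

Over either field, the simple $X\rtimes W$-modules with central character $Ws$ are induced from $X\rtimes W_s$ and are indexed by $\operatorname{Irr}W_s$. Since $\ell\nmid|W|$, reduction identifies the two sets. Let $\mathcal K$ be the free abelian group on this common set.

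By Theorem A at $v=1$, the assignment $p\mapsto[E_p(1)]$ gives isomorphisms $Q_{\mathbb C}$ and $Q_k$ onto $\mathcal K$. By Lemma 3, induction is exact and commutes with reduction. So $Q_k\circ\operatorname{red}=Q_{\mathbb C}$, and $\operatorname{red}$ is a graded isomorphism.

It follows that the two fields define the same filtration of $\mathcal K$, by the images $\mathcal K^{\ge c}$ of the spans of $\{p:|p|\ge c\}$. By (1), $\mathcal K^{\ge c}$ is spanned by simple classes. Again by (1), both $Q_{\mathbb C}$ and $Q_k$ send $\{p:|p|=c\}$ bijectively onto the simple classes in $\mathcal K^{\ge c}/\mathcal K^{>c}$. Thus $\operatorname{red}$ sends basis to basis.

The last assertion follows by inducing the lattice in $\tau$. ∎

## 6. Proof of Theorem B

Let $H$ be geometric and $k=\mathbb C$. The case of rank zero is trivial, so assume the rank is positive. We return to the original normalization of $v$, so that a priori $y\in Y\otimes\mathbb Q$. The Lie algebra of $T$ is the centre $\mathfrak z_J$ of $\operatorname{Lie}G_J$, and we use the Killing form on $V$.

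We use three known results.

**(F1)** There are an affine space $\mathfrak z_J^1$ over $\mathfrak z_J$ and maps
$$\mathbf p(x)=\exp_G(2\pi i(x-x_0))\,\vartheta,\qquad\mathbf p'(x)=\exp_T(2\pi i(x-x_1)),$$
with certain base points $x_0,x_1$. The rule $\mathbf p'(x)\mapsto\mathbf p(x)$ defines an injection $\iota$ from $T/W$ to the set of semisimple classes in $G\vartheta$ [L, 6.12, 10.2].

**(F2)** For $s\in T$, let $\mathbb H_s$ be the graded Hecke algebra with roots $R_s=\{\alpha:(\alpha,\alpha(s))\in\Sigma\}$ and labels $m_{(\alpha,\alpha(s))}$, at $r=1$. These labels are positive. It is the geometric graded algebra of $Z_G(\iota(s))$ [L, 9.3].

Its simple modules $\overline M$ with all weights in $\sum_{\alpha\in R_s^+}\mathbb Q_{\ge0}\check\alpha$ correspond bijectively to the $(f,\rho)\in\mathfrak R$ with $f_s\in\iota(s)$. This is [L, 5.14–5.15], combined with [L, 9.5(b)] for $\spadesuit=0$.

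The weights of $\overline M$ are $W$-conjugate to an element $h'-h^0\in\mathfrak z_J$. Here $h'$ is conjugate to $h_f$, and $h^0$ is a neutral element for $\mathcal C$ [L, 5.6].

**(F3)** For a graded Hecke algebra with nonzero real labels, the weight characters of the simple modules are linearly independent. This is due to Evens–Mirković and Barbasch–Ciubotaru; see [AO, Proposition 3.6] or [Ma, §3.1].

### The identification $\mathcal P(\mathbb C)=\mathfrak R$

Fix $s$. Choose $v_1=e^r>1$ such that no positive power of $v_1$ is a value $x(s)$ with $x\in X$. There is then a homomorphism $\zeta$ with $\zeta(v_1)=1$ and $\zeta(s)=0$.

Apply the reduction theorems [L, 3.2, 3.4, 4.2, 4.3] with $\spadesuit=\mathbb Qr$ and $t_0=s$. They identify the modules $\overline M$ of (F2), rescaled by $r$, with the simple $\zeta$-tempered $H_{v_1}$-modules whose weights lie in $W(s\,v_1^{Y\otimes\mathbb Q})$. By Proposition 5, these are the $E_p(v_1)$ with $s_p\in Ws$. Letting $s$ range over $T/W$ gives a bijection $\mathcal P(\mathbb C)\leftrightarrow\mathfrak R$.

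The effect of the reduction theorems on weights is given in [L, 3.1, 4.1(a)]. The generic weights of $E_p$ remain distinct at $v_1$, so
$$\operatorname{ch}E_p=\sum_{w:\ w(R_s^+)\subset R^+}\ \sum_\mu\dim\overline M_\mu\,[\,w(sv^\mu)\,].\tag{5}$$
By (F3), this formula determines $\overline M$ from $p$. So the bijection does not depend on $v_1$ or $\zeta$.

By (5), $y$ is $W$-conjugate to $\mu=h'-h^0$. Since $h^0\perp\mathfrak z_J$, we get $|p|^2=|h_f|^2-|h^0|^2$.

The elements $h'$ and $h^0$ are differentials of commuting cocharacters of $G$, so $\exp_G(2\pi i\mu)=1$. Thus $\mathbf p(x+\mu)=\mathbf p(x)$ for all $x$. By (F1), translation by $\exp_T(2\pi i\mu)$ preserves every $W$-orbit in $T$, in particular the orbit $\{1\}$. Hence $y\in Y$.

So every $E_p$ is defined over $\mathbb C[v^{\pm1}]$, and the labelling determined by (1) involves no choice of a root of $v_0$. Parts (a) and (b) now follow from Theorem A.

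### Comparison with Lusztig's bijection

Suppose $v_0=e^{r_0}$ is not a root of unity, and let $p$ correspond to $(f,\rho)$. As in [L, 9.1, 5.12], write $f=f_\diamond\exp(\xi)\exp(\nu)$ with commuting factors, where $\xi\in\mathfrak z_J$ and $\nu$ is nilpotent. Put $G'=Z_G(f_\diamond)$. Then $G''=Z_G(f_s)=Z_{G'}(\xi)$ is a Levi subgroup of $G'$, which we may take to be standard. Choose $h_f\in\operatorname{Lie}G''$.

Let $\mathbb E$ be the standard module for $G'$ with parameters $(\nu,\xi+r_0h_f,r_0,\rho)$. Lusztig's module $M_p$ is the image, under the reduction equivalences, of the simple quotient of $\mathbb E$ [L3, 1.15].

If $\xi$ is replaced by a generic central element of $\operatorname{Lie}G''$, then $\mathbb E$ is induced from the corresponding standard module for $G''$ [L3, 1.18]. The isomorphism is given by a push-forward, so it respects $\rho$. Standard modules vary algebraically with $\xi$. The resulting identity of weight characters therefore holds for our $\xi$ too.

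For $G''$, the standard module at $(\xi,r_0)=(0,1)$ is $\overline M$ [L3, 1.21]. Rescaling and twisting by the central element $\xi$ show that its weights at $(\xi,r_0)$ are the $\xi+r_0\mu$, with $\mu$ a weight of $\overline M$.

Both induction and the reduction equivalences act on weight characters by summing over minimal coset representatives. So the image of $\mathbb E$ has character (5) with $v=v_0$. By (F3), it has the same composition factors as $E_p(v_0)$. In particular $M_p$ occurs in $E_p(v_0)$.

All $D_p$ are nonzero here, by the proof of Proposition 5. So $M_p=D_{\beta(p)}$ for a permutation $\beta$ of $\mathcal P(\mathbb C)$. By (1), either $\beta(p)=p$ or $|\beta(p)|>|p|$. A point not fixed by $\beta$ would thus give an infinite strictly increasing sequence of norms. There are only finitely many norms, so $\beta$ is the identity. This proves (c). ∎

## 7. Proof of Theorem C

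Let $k=\overline{\mathbb F}_\ell$, and let $q$ be the residue cardinality of $K$. Since $\ell$ is banal, we may normalize Haar measure so that all compact open subgroups have volume in $\mathfrak o^*$.

Let $P$ be a parahoric subgroup with pro-unipotent radical $P^+$, and let $\kappa$ be a cuspidal unipotent representation of $P/P^+$. Choose a primitive idempotent $\eta\in\mathfrak o[P/P^+]$ belonging to $\kappa$, and put
$$\mathcal H_{\mathfrak o}=\eta\,C_c^\infty(\mathcal G,\mathfrak o)\,\eta.$$
This algebra, with its decomposition by double cosets, commutes with base change to $\mathbb C$ and to $k$. The simple $\mathcal H_k$-modules correspond to the irreducible $k$-representations containing the reduction of $\kappa$.

We use the following facts over $\mathbb C$ ([Mo], [L2, §1], and the proof of [L, 10.11]).

* For nonconjugate pairs $(P,\kappa)$ and $(P',\kappa')$, we have $\eta'C_c^\infty(\mathcal G,\mathbb C)\eta=0$.
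* $\mathcal H_{\mathbb C}$ has a basis $T_w$, $w\in W'_a\rtimes\Omega'$, satisfying the Iwahori–Matsumoto relations with parameters powers of $q$. Each $T_w$ is supported on one double coset, and these cosets are distinct. The group $\Omega'$ is a subgroup of the finite abelian group $N_{\mathcal G}(P)/P$.
* Each parahoric subalgebra consists of the functions supported on a parahoric subgroup containing $P$.
* Using characters of $\Omega'$, the algebra $\mathcal H_{\mathbb C}$ splits into factors whose Iwahori–Matsumoto presentations are those of geometric algebras $H$ at $v=\sqrt q$. The sets $\mathfrak R$ of all these factors partition $\mathfrak R_{\mathcal G}$.

The first fact persists over $\mathfrak o$ and $k$. So the unipotent $k$-representations are the disjoint union of the sets $\operatorname{Irr}\mathcal H_k$.

**Step 1: the $T_w$ form a basis of $\mathcal H_{\mathfrak o}$.** Write $\mathcal H_{\mathfrak o}=\bigoplus_w\mathfrak o\,c_wT_w$ with $c_w\in\mathbb C^*$.

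The pairing $(a,b)\mapsto(a*b)(1)$ between $P^+$-biinvariant $\mathfrak o$-valued functions on $PgP$ and on $Pg^{-1}P$ is perfect. It remains perfect after cutting by $\eta$ on both sides. The value $(T_w*T_{w^{-1}})(1)$ is a power of $q$ times $\dim\kappa/\operatorname{vol}P$, which is a unit. Hence every product $c_wc_{w^{-1}}$ is a unit.

In particular $c_w$ is a unit when $w^2=1$. If $\omega\in\Omega'$ has order $j$, then $(c_\omega T_\omega)^j=c_\omega^j\eta$, so $c_\omega\in\mathfrak o$. The same holds for $\omega^{-1}$, so $c_\omega$ is a unit.

Taking products shows that every $T_w$ lies in $\mathcal H_{\mathfrak o}$, that is, $c_w^{-1}\in\mathfrak o$. Since $c_wc_{w^{-1}}$ is a unit, each $c_w$ is a unit.

**Step 2: the simple modules.** The order of $\Omega'$ is prime to $\ell$, so the splitting into geometric algebras is defined over $\mathfrak o$. Thus $\mathcal H_k$ is the product of the corresponding algebras $H_{v_0}$, where $v_0$ is the reduction of $\sqrt q$.

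Their parahoric subalgebras are semisimple, by Maschke's theorem for the parahoric subgroups. Their Weyl groups are subquotients of the Weyl group of $G$, so they have order prime to $\ell$.

Theorem A and Proposition 6 now identify $\operatorname{Irr}H_{v_0}$ with the set of $p\in\mathcal P(\mathbb C)=\mathfrak R$ such that $s_p$ has finite order prime to $\ell$.

**Step 3: the condition on $f_s$.** In the notation of [L, 6.4, 8.1, 9.2], write $s_p=\mathbf p'(x)$ and $f_s=\mathbf p(x)$, with $x=\sum\xi_ib'_i$. The base points are $x_0=b'_0$ and $x_1=b'_{k_0}/n_{k_0}$.

The integers $n_i$, $d_i$, $z_i$, the order of $\vartheta$, and the indices of connection of the root systems involved have only prime factors that divide the order of the Weyl group of $G$. So they are units in $\mathbb Z_{(\ell)}$.

Hence $s_p$ has finite order prime to $\ell$ exactly when the root values $z_i(\xi_i-\delta_{i,k_0}/n_{k_0})$ lie in $\mathbb Z_{(\ell)}$. Using [L, 6.9], $f_s$ has finite order prime to $\ell$ exactly when the root values $\xi_i-\delta_{i,0}$ lie in $\mathbb Z_{(\ell)}$. Both conditions say that all $\xi_i\in\mathbb Z_{(\ell)}$. This gives the bijection.

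**Step 4: reduction.** Let $s_p$ have finite order prime to $\ell$. By Theorem B(c) and Proposition 5, the Hecke module of $\pi(f,\rho)$ is $E_p(\sqrt q)$. By Proposition 6, its reduction is $E_{\bar p}(v_0)$. The last assertion of Theorem C is now (1). ∎
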